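\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newcommand{\ff}{{\mathcal F}}
\newcommand{\g}{{\mathcal G}}
\newcommand{\dd}{{\mathcal D}}
\newcommand{\cc}{{\mathcal C}}
\newcommand{\ee}{{\mathcal E}}
\newcommand{\hh}{{\mathcal H}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cla}[thm]{Claim}
\newtheorem{obs}[thm]{Observation}
\newtheorem{gypo}{Conjecture}
\newtheorem{opr}{Definition}
\newtheorem*{thm*}{Theorem}

\title{Beyond Frankl's range in the Erd\H os Matching Conjecture, for every matching number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $s\ge 2$ and $p\le \frac 3{4(s+1)}$. We prove that any $s+1$ families in $2^{[n]}$, each of $p$-biased measure greater than $1-(1-p)^s$, have pairwise disjoint representatives. The bound on the measure is sharp, and there is no restriction on $n$. The proof distributes the ground set by means of an auction.

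We deduce that for every fixed $s\ge 2$ the Erd\H os Matching Conjecture, its rainbow version, and its Hilton--Milner-type strengthening proposed by Frankl and Kupavskii all hold for $n\ge (\frac43+o(1))(s+1)k$, where $o(1)\to0$ as $n\to\infty$. For the Erd\H os Matching Conjecture itself, the best previous range valid for every $s$ was $n\ge (2s+1)k-s$, and the constant $\frac53$ was known for large $s$.
\end{abstract}
\maketitle

\section{Introduction}

We write $[n]:=\{1,\ldots,n\}$ and $[a,b]:=\{a,\ldots,b\}$, and denote by $2^{[n]}$ and $\binom{[n]}k$ the collections of all subsets and of all $k$-subsets of $[n]$. For a family $\ff\subset 2^{[n]}$, the \textit{matching number} $\nu(\ff)$ is the largest number of pairwise disjoint sets in $\ff$. The \textit{covering number} $\tau(\ff)$ is the smallest size of a set that meets all members of $\ff$.

\begin{opr}
Families $\ff_1,\ldots,\ff_{s+1}\subset 2^{[n]}$ are \textit{cross-dependent} if one cannot select pairwise disjoint sets $F_i\in\ff_i$, $i\in[s+1]$.
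\end{opr}

If $\emptyset\notin\ff$, then $\nu(\ff)\le s$ means exactly that $s+1$ copies of $\ff$ are cross-dependent. For $0<p<1$, the \textit{$p$-biased measure} of $\ff$ is
$$\mu_p(\ff):=\sum_{F\in\ff}p^{|F|}(1-p)^{n-|F|}.$$

\noindent\textbf{Example.} The family of all sets that meet $[s]$ has matching number $s$ and measure $1-(1-p)^s$. It has $\binom nk-\binom{n-s}k$ members of size $k$.\\

Our first result states that this example is optimal for the biased measure, even if the $s+1$ families are allowed to be different.

\begin{thm}\label{thmbias}
Let $s\ge 2$ and $0<p\le \frac{3}{4(s+1)}$. For every $n$ and all cross-dependent $\ff_1,\ldots,\ff_{s+1}\subset 2^{[n]}$ we have
$$\min_i\mu_p(\ff_i)\le 1-(1-p)^s.$$
\end{thm}

For $p>\frac1{s+1}$ no such bound holds, since the family $\{F:|F|>\frac n{s+1}\}$ has measure tending to $1$. Thus the range of $p$ in Theorem~\ref{thmbias} is within a factor $\frac43$ of the largest conceivable one. The case $p=\frac12$ of the problem for a single family is the question of Erd\H os studied by Kleitman \cite{Kl}, and the sum of the sizes of cross-dependent families was maximized by Frankl and Kupavskii \cite{FK19}.

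\subsection{The Erd\H os Matching Conjecture}

The main motivation for Theorem~\ref{thmbias} comes from the uniform problem.

\begin{gypo}[Erd\H os \cite{E}]\label{conjemc}
If $n\ge (s+1)k$ and $\ff\subset\binom{[n]}k$ satisfies $\nu(\ff)\le s$, then
$$|\ff|\le\max\Bigl\{\binom nk-\binom{n-s}k,\ \binom{(s+1)k-1}k\Bigr\}.$$
\end{gypo}

The case $s=1$ is the Erd\H os--Ko--Rado theorem \cite{EKR}, and the conjecture is settled for $k\le3$ \cite{EG,LM,F17}. For general $k$ and $s$ the strongest result is the following.

\begin{thm*}[Frankl \cite{F13}]
Conjecture~\ref{conjemc} holds for $n\ge(2s+1)k-s$.
\end{thm*}

The later extensions of this range that we know of require $s$ to be large, or $k$ to be small. Frankl and Kupavskii \cite{FK22} reached $n\ge\frac53sk-\frac23s$ for $s$ above an absolute constant. For fixed $k$ and $s\ge s_0(k)$, Cao, Liu and Zhang \cite{CLZ} reached $n\ge(k+1)s$, and Chi, Sun and Wang \cite{CSW} then proved the conjecture for all $n$. The last two results say nothing about the opposite regime, in which $s$ is fixed and $k$ is proportional to $n$. This is the regime that we treat. (A proof of the whole conjecture is announced in \cite{M}, but the subsequent work \cite{CSW} regards the problem as open.)

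Aharoni and Howard \cite{AH} and Huang, Loh and Sudakov \cite{HLS} conjectured that the bound of Conjecture~\ref{conjemc} also holds for the smallest of $s+1$ cross-dependent families. This \textit{rainbow} version is known for $n\ge Csk$ with a large absolute constant $C$ \cite{KLLM}, and with $C$ about $3e$ when $s$ is large \cite{K}. We prove the following.

\begin{thm}\label{thmrain}
For every $s\ge2$ and $\varepsilon>0$ there is $n_0$ such that the following holds whenever $n\ge n_0$ and $n\ge(\frac43+\varepsilon)(s+1)k$. If $\ff_1,\ldots,\ff_{s+1}\subset\binom{[n]}k$ are cross-dependent, then
$$\min_i|\ff_i|\le\binom nk-\binom{n-s}k.$$
In particular, Conjecture~\ref{conjemc} holds in this range.
\end{thm}

For instance, for $s=5$ the conjecture concerns the ratios $n/k\ge6$. Frankl's theorem covers $n/k\ge 11$, while Theorem~\ref{thmrain} covers every fixed ratio above $8$ once $n$ is large.

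\subsection{A Hilton--Milner-type result}

Let $\hh^{(k)}(n,s)$ consist of the set $[s+1,s+k]$, all $k$-sets meeting $[s-1]$, and all $k$-sets that contain $s$ and meet $[s+1,s+k]$. It has matching number $s$, covering number $s+1$, and size
\begin{equation}\label{eqhm}
|\hh^{(k)}(n,s)|=\binom nk-\binom{n-s}k+1-\binom{n-s-k}{k-1}.
\end{equation}
Frankl and Kupavskii \cite[Conjecture 2]{FK19} proposed a list of candidates for the largest family with $\nu(\ff)=s<\tau(\ff)$, and $\hh^{(k)}(n,s)$ is on this list. It is the largest for $s=1$ by the Hilton--Milner theorem \cite{HM}, and for $n>2k^3s$ by a result of Bollob\'as, Daykin and Erd\H os \cite{BDE}. The case of fixed $k$ and large $s$ is resolved in \cite{CSW}. For general $k$ one has the following.

\begin{thm*}[Frankl and Kupavskii \cite{FK19}]
Let $k\ge3$ and $n\ge(s+\max\{25,2s+2\})k$. If $\ff\subset\binom{[n]}k$ satisfies $\nu(\ff)=s<\tau(\ff)$, then $|\ff|\le|\hh^{(k)}(n,s)|$.
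\end{thm*}

They also obtained this bound for $n\ge(2+o(1))sk$ as $s\to\infty$. Our last result lowers the constant to $\frac43$, and does so for every $s$.

\begin{thm}\label{thmhil}
For every $s\ge2$ and $\varepsilon>0$ there is $n_0$ such that the following holds whenever $k\ge3$, $n\ge n_0$ and $n\ge(\frac43+\varepsilon)(s+1)k$. If $\ff\subset\binom{[n]}k$ satisfies $\nu(\ff)=s<\tau(\ff)$, then $|\ff|\le|\hh^{(k)}(n,s)|$.
\end{thm}

Theorem~\ref{thmbias} is proved in Section~\ref{secbias}. We regard the families as bidders and sell the elements of $[n]$ one at a time. The idea of attaching to each position the share of the total budget needed to win from it comes from the Richman and poorman games of Lazarus, Loeb, Propp, Stromquist and Ullman \cite{LLPSU}. Bidding games were used in fair division by Babaioff, Ezra and Feige \cite{BEF}, and the link between fair division and the rainbow conjecture was found by Babichenko, Feldman, Holzman and Narayan \cite{BFHN}. The new ingredients here are an explicit potential that depends only on the measure of a family, and the inequality of Lemma~\ref{lemkey}.

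Theorems~\ref{thmrain} and~\ref{thmhil} are derived in Section~\ref{secunif}. The passage from the biased measure to uniform families follows the strategy of Ellis, Keller and Lifshitz \cite{EKL}, and the last step in the proof of Theorem~\ref{thmhil} adapts an argument from \cite{FK19}.

We use the standard notation $\ff(i):=\{F\setminus\{i\}:i\in F\in\ff\}$ and $\ff(\bar i):=\{F\in\ff:i\notin F\}$. Both are viewed as families on $[n]\setminus\{i\}$.

\section{Proof of Theorem \ref{thmbias}}\label{secbias}

Put $q:=1-p$ and $c:=p/q$. Since $s\ge2$, we have $p\le\frac1{s+2}\le\frac14$, and hence $c\le\frac1{s+1}$. Define $\psi:[0,1]\to[0,1]$ by
$$\psi(b):=\begin{cases}q^{1/b-1},& c\le b\le 1,\\ \frac bc\, q^{1/c-1},& 0\le b\le c.\end{cases}$$
This is a continuous increasing bijection. Let $\varphi$ be its inverse. Note that $\varphi(q^s)=\frac1{s+1}$. Theorem~\ref{thmbias} is therefore an immediate consequence of the following statement.

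\begin{thm}\label{thmsum}
Let $s\ge2$ and $0<p\le\frac3{4(s+1)}$. If $\ff_1,\ldots,\ff_{s+1}\subset2^{[n]}$ are cross-dependent, then
$$\sum_{i=1}^{s+1}\varphi\bigl(1-\mu_p(\ff_i)\bigr)\ge1.$$
\end{thm}

For each $t\in[s]$, equality is attained when $t+1$ of the families consist of all sets meeting $[t]$ and the others equal $2^{[n]}$. The proof rests on the next lemma.

\begin{lem}\label{lemkey}
Let $0<p\le\frac14$ and $h>0$. Put
$$\eta:=\min\{1,h/c\},\qquad\theta:=\frac1{4-3\eta},\qquad\alpha:=p(1-\theta\eta).$$
Suppose that $0\le x\le y\le1$, $y-x\le h$ and $\psi(b)=q\psi(y)+p\psi(x)$. Then
\begin{equation}\label{eqkey}
y-b\le h(\alpha+\theta b).
\end{equation}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thmsum}]
Passing to upward closures preserves cross-dependence and does not decrease the measures, so we may assume that the families are up-sets. Put $b_i:=\varphi(1-\mu_p(\ff_i))$. We show by induction on $n$ that $\sum_ib_i<1$ implies the existence of pairwise disjoint representatives. For $n=0$ each $b_i$ is $0$ or $1$. Hence all of them are $0$, and every family contains $\emptyset$.

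For $n\ge1$ put
$$y_i:=\varphi\bigl(1-\mu_p(\ff_i(\bar n))\bigr),\qquad x_i:=\varphi\bigl(1-\mu_p(\ff_i(n))\bigr).$$
Then $x_i\le y_i$ and $\psi(b_i)=q\psi(y_i)+p\psi(x_i)$. We think of $y_i-x_i$ as the bid of the $i$-th family for the element $n$. Let $h:=y_j-x_j$ be the highest bid. We claim that
\begin{equation}\label{eqbid}
\sum_i(y_i-b_i)\le h.
\end{equation}
This is clear if $h=0$. Otherwise we apply Lemma~\ref{lemkey} to each $i$ with the same $h$, and obtain
$$\sum_i(y_i-b_i)\le h\bigl((s+1)\alpha+\theta\bigr)\le h\Bigl(\frac34(1-\theta\eta)+\theta\Bigr)=h.$$
By \eqref{eqbid},
$$x_j+\sum_{i\ne j}y_i=\sum_iy_i-h\le\sum_ib_i<1.$$
By induction, the families $\ff_j(n)$ and $\ff_i(\bar n)$, $i\ne j$, have pairwise disjoint representatives. It remains to add $n$ to the $j$-th of them.
\end{proof}

For the proof of the lemma we need two properties of $\psi$.

\begin{obs}\label{obs}
The function $\psi(b)/b$ is non-increasing, and $\psi(b)\le q^{1/b-1}$ for $p\le b\le1$.
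\end{obs}

Indeed, $q^{1/b-1}/b$ increases for $b\le\ln\frac1q$ and decreases afterwards. We have $p\le\ln\frac1q\le c$, and this function takes equal values at $p$ and $c$.

\begin{proof}[Proof of Lemma \ref{lemkey}]
\textbf{Case 1: $y\le c$.} Here $\psi$ is linear, so $b=qy+px$. With $d:=y-x$ we have $y-b=pd$, $b\ge qd$ and $d\le c\eta\le h$. Hence
$$h(\alpha+\theta b)\ge d\alpha+c\eta\theta qd=d(\alpha+p\theta\eta)=pd.$$

In the remaining cases $y>c$. Define $b'$ by $y-b'=h(\alpha+\theta b')$, and put $t:=\frac1{b'}-\frac1y$. It suffices to show that $b\ge b'$. We will check that
\begin{equation}\label{eqgoal}
b'\ge p,\qquad 0\le t\le1,\qquad\frac{\psi(x)}{\psi(y)}\ge1-t.
\end{equation}
Given \eqref{eqgoal}, Observation~\ref{obs} and the convexity of $t\mapsto q^t$ yield
$$\psi(b')\le q^t\psi(y)\le(1-pt)\psi(y)\le q\psi(y)+p\psi(x)=\psi(b),$$
as required.\medskip

\textbf{Case 2: $y>c$ and $h\ge c$.} Now $\alpha=0$ and $\theta=1$. Replacing $h$ by $\min\{h,y\}$ preserves the assumptions and strengthens \eqref{eqkey}, so we may suppose that $h\le y$. Then $b'=\frac y{1+h}\ge\frac y{1+y}\ge p$ and $t=h/y$. By Observation~\ref{obs}, $\psi(x)/\psi(y)\ge x/y\ge1-t$.\medskip

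\textbf{Case 3: $h<c<y$.} Since $\psi$ is increasing, it is enough to verify \eqref{eqgoal} for $x=y-h$. Put
$$X:=\frac xc,\qquad Y:=\frac yc=X+\eta>1,\qquad\sigma:=\theta\eta\le1,\qquad\rho:=1-p(1-\sigma)\le1.$$
Solving for $b'$ gives
$$b'=p\Bigl(\eta+\frac X\rho\Bigr)\ge pY>p,\qquad t=\frac{\eta\rho+\sigma X}{Y(X+\eta\rho)}\in[0,1].$$
Put $\kappa:=\frac1c\ln\frac1q$. The ratio $\psi(cz)/\psi(c)$ equals $z$ for $z\le1$ and $e^{\kappa(1-1/z)}$ for $z\ge1$. We use the Taylor estimates
\begin{equation}\label{eqtaylor}
\kappa\le1-\frac p2,\qquad\qquad e^{-v}\ge1-v+\frac25v^2\quad\text{for }0\le v\le\frac12.
\end{equation}

\textit{Suppose first that $X\ge1$.} Then $\psi(x)/\psi(y)=e^{-v}$ with $v=\frac{\kappa\eta}{XY}\le\frac12$, so we need $v-\frac25v^2\le t$. Writing $z:=\kappa/X\le1$, we have
$$\frac{Y^2}\eta\Bigl(v-\frac25v^2\Bigr)=\kappa+\eta\Bigl(z-\frac25z^2\Bigr)\le\kappa+\frac35\eta,\qquad\frac{Y^2}\eta\, t\ge\rho+\theta X\ge\rho+\theta.$$
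Since $\rho-\kappa\ge p(\sigma-\frac12)$, it is enough to show that
$$\theta+p\Bigl(\sigma-\frac12\Bigr)\ge\frac35\eta.$$
This is linear in $p$, so we check it at $p=0$ and $p=\frac14$. For $p=0$ it follows from $\eta(4-3\eta)\le\frac43$. For $p=\frac14$, after multiplication by $40(4-3\eta)$, it becomes $72\eta^2-71\eta+20\ge0$, and the discriminant is negative.\smallskip

\textit{Suppose now that $X<1$.} Put $u:=Y-1$ and $j:=1-\eta$. Then $0<u,j<1$, $X=u+j$ and $1-\sigma=\frac{4j}{1+3j}$. We have
$$Y(1-t)=u+\frac{(1-\sigma)X}{X+\eta\rho}=u+\frac{4jX}\Delta,\qquad\text{where }\ \Delta:=(1+3j)Y-4pj\eta.$$
On the other hand, $\psi(x)/\psi(y)=Xe^{-\kappa u/Y}$ and $u/Y\le\frac12$. By \eqref{eqtaylor},
$$Ye^{-\kappa u/Y}\ge1+u\Bigl(1-\kappa+\frac{2\kappa^2u}{5Y}\Bigr)\ge1+u\Bigl(\frac p2+\frac{2(1-p)u}{5Y}\Bigr).$$
In the second step we used that the first bracket decreases in $\kappa$ on $[0,1]$, and that $(1-\frac p2)^2\ge1-p$. As $1-\frac uX=\frac jX$, it suffices to prove that
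\begin{equation}\label{eqlast}
\frac{4j}\Delta-\frac jX\le u\Bigl(\frac p2+\frac{2(1-p)u}{5Y}\Bigr).
\end{equation}
For fixed $u$ and $j$, the left hand side is convex in $p$ and the right hand side is linear. So again we may assume that $p\in\{0,\frac14\}$. A direct computation shows that the left hand side of \eqref{eqlast} equals
$$\frac{j\eta(3u-1+4pj)}{X\Delta}.$$

For $p=0$, inequality \eqref{eqlast} reads $5j\eta(3u-1)\le2u^2X(1+3j)$. We have $3u-1\le4u^3$ and $X\ge u(1+j)$. Thus it is enough to have $10j(1-j)\le(1+j)(1+3j)$, that is, $13j^2-6j+1\ge0$. This holds for all $j$.

For $p=\frac14$ we have $\eta(3u-1+j)=\eta(3u-\eta)\le\frac94u^2$ and $\Delta\ge(1+2j)Y$. The right hand side of \eqref{eqlast} is at least $\frac{u(1+3u)}{8Y}$. Thus it is enough to have
$$18uj\le(1+3u)(u+j)(1+2j).$$
By the AM--GM inequality applied to each factor, the product on the right is at least $8\sqrt6\,uj>18uj$. This completes the proof of \eqref{eqgoal} and of the lemma.
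\end{proof}

\section{Proof of Theorems \ref{thmrain} and \ref{thmhil}}\label{secunif}

We first show that a counterexample to either theorem is almost covered by $s$ elements. We then compare what it gains outside these elements with what it loses on them.

\subsection{Comparing two biased measures}

Let $0<p<p'<1$ and $t:=\frac{\ln(1-p')}{\ln(1-p)}>1$. For $0\le d_1\le d_0\le1$ we have
\begin{equation}\label{eqtwo}
(1-p')d_0^t+p'd_1^t\le\bigl((1-p)d_0+pd_1\bigr)^t,
\end{equation}
with equality only if $d_1\in\{0,d_0\}$. Indeed, for fixed $d_0>0$ the $t$-th root of the left hand side is strictly convex in $d_1$, and it agrees with $(1-p)d_0+pd_1$ at $d_1=0$ and $d_1=d_0$. By induction on $n$, \eqref{eqtwo} gives the well-known inequality
\begin{equation}\label{eqmono}
\mu_{p'}(\dd)\le\mu_p(\dd)^t\qquad\text{for every down-set }\dd\subset2^{[n]}.
\end{equation}

We need a qualitative description of near-equality in \eqref{eqmono}. Much more precise statements can be found in \cite{EKL}, but we include a short proof. The \textit{influence} of $i$ on a down-set $\dd$ is $\mu_p(\dd(\bar i))-\mu_p(\dd(i))$. By the Margulis--Russo formula, the influences sum to $-\frac d{dp}\mu_p(\dd)$. We use the following form of the Kahn--Kalai--Linial theorem \cite{KKL,T}: for every $\delta>0$ there is $\gamma>0$ such that, if $p$ and $\mu_p(\dd)$ lie in $[\delta,1-\delta]$ and the influences sum to at most $1/\delta$, then some influence is at least $\gamma$.

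\begin{lem}\label{lemstab}
Fix an integer $s\ge0$ and $0<p_1<p_0<1$. Consider a sequence of down-sets $\dd$ such that
$$\mu_{p_1}(\dd)\le(1-p_1)^s+o(1),\qquad\mu_{p_0}(\dd)\ge(1-p_0)^s-o(1).$$
Then one can choose $s$-element sets $S$ so that a $p_0$-random subset of the complement of $S$ belongs to $\dd$ with probability $1-o(1)$.
\end{lem}

\begin{proof}
We use induction on $s$, the case $s=0$ being trivial. By \eqref{eqmono}, $\mu_p(\dd)=(1-p)^s+o(1)$ uniformly for $p\in[p_1,p_0]$. Put $p_2:=(p_1+p_0)/2$. By the mean value theorem, for some $p\in[p_1,p_2]$ the influences sum to at most $1/(p_2-p_1)$. Hence there is an element $i$ such that $d_0:=\mu_p(\dd(\bar i))$ and $d_1:=\mu_p(\dd(i))$ differ by at least a constant $\gamma>0$.

Apply \eqref{eqmono} to $\dd(\bar i)$ and $\dd(i)$ with $p'=p_0$. We get
$$(1-p_0)d_0^t+p_0d_1^t\ge\mu_{p_0}(\dd)=\bigl((1-p)d_0+pd_1\bigr)^t+o(1).$$
The equality case of \eqref{eqtwo} and compactness imply that $d_1=o(1)$.

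Consequently $d_0=(1-p)^{s-1}+o(1)$, and by \eqref{eqmono} we have $\mu_{p_2}(\dd(\bar i))\le(1-p_2)^{s-1}+o(1)$. Also, $\mu_{p_0}(\dd(i))\le d_1=o(1)$, and so $\mu_{p_0}(\dd(\bar i))\ge(1-p_0)^{s-1}-o(1)$. We apply the induction hypothesis to $\dd(\bar i)$ with $p_2$ in place of $p_1$, and add $i$ to the resulting set.
\end{proof}

\subsection{Approximate structure}

For the rest of this section $s\ge2$ is fixed, $p_0:=\frac3{4(s+1)}$, and we consider sequences of parameters with
\begin{equation}\label{eqpar}
n\to\infty,\qquad k/n\to\pi\in(0,p_0).
\end{equation}
In particular, $n\ge(s+2)k$ for large $n$.

\begin{lem}\label{lemapp}
Assume \eqref{eqpar}. Let $\ff_1,\ldots,\ff_{s+1}\subset\binom{[n]}k$ be cross-dependent families, each of size at least $\binom nk-\binom{n-s}k-o\bigl(\binom nk\bigr)$. Then for each $i$ there is an $s$-element set $S_i$ that is disjoint from only $o\bigl(\binom nk\bigr)$ members of $\ff_i$.
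\end{lem}

\begin{proof}
Let $\dd_i$ be the down-set of all subsets of $[n]$ that contain no member of $\ff_i$. Its density on the $k$-th level, and hence on every higher level, is at most $(1-\pi)^s+o(1)$. For fixed $p>\pi$, a $p$-random set has at least $k$ elements with probability $1-o(1)$. Therefore $\mu_p(\dd_i)\le(1-\pi)^s+o(1)$. Applying \eqref{eqmono} and letting $p$ decrease to $\pi$, we obtain
\begin{equation}\label{equp}
\mu_{p'}(\dd_i)\le(1-p')^s+o(1)\qquad\text{for every fixed }p'\in(\pi,1).
\end{equation}

The families $2^{[n]}\setminus\dd_i$ are cross-dependent, so Theorem~\ref{thmsum} with $p=p_0$ gives $\sum_i\varphi(\mu_{p_0}(\dd_i))\ge1$. By \eqref{equp}, each of the $s+1$ summands is at most $\frac1{s+1}+o(1)$. Hence each of them tends to $\frac1{s+1}$, that is, $\mu_{p_0}(\dd_i)\to(1-p_0)^s$.

Now Lemma~\ref{lemstab}, with any $p_1\in(\pi,p_0)$, provides an $s$-element set $S_i$ such that a $p_0$-random subset of $[n]\setminus S_i$ contains a member of $\ff_i$ with probability $o(1)$. This random set has at least $k$ elements with probability $1-o(1)$. So $\ff_i$ has density $o(1)$ in $\binom{[n]\setminus S_i}k$.
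\end{proof}

Put $N:=n-s$. For $\ff\subset\binom{[n]}k$ and $a\in[s]$ define
$$\g(\ff):=\{F\in\ff:F\cap[s]=\emptyset\},\qquad\ff[a]:=\{F\setminus\{a\}:F\in\ff,\ F\cap[s]=\{a\}\},$$
$$\lambda_a(\ff):=\binom N{k-1}-|\ff[a]|,\qquad\Lambda(\ff):=\sum_{a=1}^s\lambda_a(\ff).$$
Comparing $\ff$ with the family of all $k$-sets meeting $[s]$, we see that
\begin{equation}\label{eqbal}
|\ff|\le\binom nk-\binom{n-s}k+|\g(\ff)|-\Lambda(\ff).
\end{equation}

\begin{lem}\label{lemloc}
Assume \eqref{eqpar}. Let $\ff_1,\ldots,\ff_{s+1}\subset\binom{[n]}k$ be cross-dependent, and suppose that $\g:=\g(\ff_{s+1})$ is non-empty and has size $o\bigl(\binom nk\bigr)$. Then
$$\frac1{|\g|}\sum_{a=1}^s\lambda_a(\ff_a)\to\infty.$$
\end{lem}

\begin{proof}
Put $g:=|\g|/\binom Nk=o(1)$, and write $|\g|=\binom x{N-k}$ with a real $x\in[N-k,N]$. We apply Lov\'asz's form of the Kruskal--Katona theorem \cite{L} to the complements of the members of $\g$ in $[s+1,n]$. It shows that at least $\binom x{N-2k}$ of the $2k$-subsets of $[s+1,n]$ contain a member of $\g$. The factors in the product $g=\prod_{i=0}^{N-k-1}\frac{x-i}{N-i}$ are non-increasing in $i$. Hence the proportion of such $2k$-subsets is at least
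$$\prod_{i=0}^{N-2k-1}\frac{x-i}{N-i}\ge g^{\frac{N-2k}{N-k}}\ge g^{1-k/n}.$$

Since $n\ge(s+2)k$, we can choose uniformly at random pairwise disjoint sets $B_1,\ldots,B_s,B\subset[s+1,n]$ with $|B_a|=k-1$ and $|B|=2k$. If $B$ contains a member of $\g$, then by cross-dependence $B_a\notin\ff_a[a]$ for some $a$. Therefore
$$\sum_{a=1}^s\lambda_a(\ff_a)\ge\binom N{k-1}g^{1-k/n}\ge\frac kn\,g^{-k/n}\,|\g|.$$
The lemma follows because $k/n\to\pi>0$ and $g\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmrain}}

Suppose that there are counterexamples with $n\to\infty$. Put $k':=\lfloor n/((\frac43+\varepsilon)(s+1))\rfloor\ge k$, and replace each $\ff_i$ by the family of all $k'$-sets that contain a member of $\ff_i$. The new families are cross-dependent. Each of them misses fewer than $\binom{n-s}{k'}$ sets, since otherwise, by the Kruskal--Katona theorem, $\ff_i$ would miss at least $\binom{n-s}k$ sets. So we may assume that $k=k'$, and \eqref{eqpar} holds.

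Left shifting preserves sizes and cross-dependence (see \cite{HLS}), so we may also assume that the families are shifted. In a shifted family, the number of members that avoid an $s$-element set is smallest when this set is $[s]$. Thus Lemma~\ref{lemapp} gives $|\g(\ff_i)|=o\bigl(\binom nk\bigr)$ for all $i$.

By \eqref{eqbal}, we have $|\g(\ff_i)|>\Lambda(\ff_i)$ for all $i$. Number the families so that $\g(\ff_{s+1})$ is the largest of the $\g(\ff_i)$. It is non-empty, and
$$\sum_{a=1}^s\lambda_a(\ff_a)\le\sum_{a=1}^s\Lambda(\ff_a)<s\,|\g(\ff_{s+1})|.$$
This contradicts Lemma~\ref{lemloc}.\qed

\subsection{Proof of Theorem \ref{thmhil}}

Suppose that there are counterexamples $\ff$ with $n\to\infty$. By the theorem of Frankl and Kupavskii quoted in the introduction, the ratio $n/k$ is bounded. Passing to a subsequence, we may assume \eqref{eqpar}. Put $m:=\binom{n-s-k}{k-1}$, and note that
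$$m\le\Bigl(1-\frac kn\Bigr)^{k-1}\binom n{k-1}=o\Bigl(\binom nk\Bigr).$$
In view of \eqref{eqhm}, Lemma~\ref{lemapp} applies to $s+1$ copies of $\ff$. After relabelling the ground set, $\g:=\g(\ff)$ has size $o\bigl(\binom nk\bigr)$. It is non-empty because $\tau(\ff)>s$. By Lemma~\ref{lemloc},
\begin{equation}\label{eqsmall}
|\g|=o(\Lambda(\ff)).
\end{equation}

The next claim is a version of an argument in \cite[Section 2]{FK19}.

\begin{cla}\label{cla}
Let $A_1,A_2\in\g$, not necessarily distinct, and put $\cc_i:=\binom{[s+1,n]\setminus A_i}{k-1}$. Then $\Lambda(\ff)\ge|\cc_1\cup\cc_2|$.
\end{cla}

\begin{proof}
For $j\in[s]$, let $\ee_j$ consist of the sets that lie in at least $j$ of the families $\ff[1],\ldots,\ff[s]$. Then $\ee_1\supset\ldots\supset\ee_s$ and $\Lambda(\ff)=\sum_j\bigl(\binom N{k-1}-|\ee_j|\bigr)$. Choose $i\in\{1,2\}$ so that
$$2|\cc_i\cap\ee_s|\ge|(\cc_1\cup\cc_2)\cap\ee_s|.$$

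The $s$ families $\ee_j\cap\cc_i$ have no pairwise disjoint representatives $B_j$. Otherwise we could greedily pick distinct $a_j\in[s]$ with $B_j\in\ff[a_j]$, and the sets $B_j\cup\{a_j\}$ together with $A_i$ would show that $\nu(\ff)>s$.

Since $n\ge(s+2)k$, we can choose uniformly at random $s+1$ pairwise disjoint sets $B_1,\ldots,B_{s-1},B',B''\in\cc_i$. Suppose that $w$ of the sets $B',B''$ lie in $\ee_s$. Then $B_j\notin\ee_j$ for at least $w$ indices $j<s$. Indeed, if there were fewer such indices, these $w$ sets could represent $\ee_s$ and replace all the failing $B_j$. Taking expectations, we get
$$\sum_{j<s}|\cc_i\setminus\ee_j|\ge2|\cc_i\cap\ee_s|\ge|(\cc_1\cup\cc_2)\cap\ee_s|.$$
Adding $|(\cc_1\cup\cc_2)\setminus\ee_s|$ to both sides proves the claim.
\end{proof}

If $|\g|=1$, then Claim~\ref{cla} gives $\Lambda(\ff)\ge m$. By \eqref{eqhm} and \eqref{eqbal} we get $|\ff|\le|\hh^{(k)}(n,s)|$, a contradiction.

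If $|\g|\ge2$, take distinct $A_1,A_2\in\g$. The members of $\cc_2$ that contain a fixed element of $A_1\setminus A_2$ do not belong to $\cc_1$. Hence
$$\Lambda(\ff)\ge m+\binom{n-s-k-1}{k-2}=\Bigl(1+\frac{k-1}{n-s-k}\Bigr)m\ge\Bigl(1+\frac\pi2\Bigr)m$$
for large $n$, where $\pi$ is the limit in \eqref{eqpar}. Together with \eqref{eqsmall} this gives $\Lambda(\ff)-|\g|>m$, and \eqref{eqbal} again yields $|\ff|\le|\hh^{(k)}(n,s)|$. This contradiction proves the theorem.\qed

\section{Conclusion}

Our results do not settle the Erd\H os Matching Conjecture. For fixed $s$ they leave open the ratios $n/k$ between $s+1$ and $\frac43(s+1)$. Moreover, Theorems~\ref{thmrain} and~\ref{thmhil} require $n$ to be large in terms of $s$ and $\varepsilon$, although Theorem~\ref{thmbias} has no such restriction.

The natural next goal is to prove Theorem~\ref{thmbias} for all $p\le\frac1{s+1}$. The auction in Section~\ref{secbias} sells the elements in an arbitrary order and uses nothing about a family except its measure. For shifted families the elements can be sold in decreasing order of influence, and a potential that also records the largest influence may allow one to go further.

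\begin{thebibliography}{99}
\bibitem{AH} R. Aharoni, D. Howard, \textit{Size conditions for the existence of rainbow matchings}, preprint.
\bibitem{BEF} M. Babaioff, T. Ezra, U. Feige, \textit{Fair-share allocations for agents with arbitrary entitlements}, Proc. 22nd ACM Conference on Economics and Computation (2021).
\bibitem{BFHN} Y. Babichenko, M. Feldman, R. Holzman, V. V. Narayan, \textit{Fair division via quantile shares}, Proc. 56th ACM Symposium on Theory of Computing (2024).
\bibitem{BDE} B. Bollob\'as, D. E. Daykin, P. Erd\H os, \textit{Sets of independent edges of a hypergraph}, Quart. J. Math. Oxford 27 (1976), 25--32.
\bibitem{CLZ} M. Cao, H. Liu, H. Zhang, \textit{A near-optimal linear range for the Erd\H os Matching Conjecture}, arXiv:2608.19118.
\bibitem{CSW} C. Chi, S. Sun, Y. Wang, \textit{A proof of the Erd\H os Matching Conjecture for large matchings via sharp tail probability for sums of i.i.d. nonnegative random variables}, arXiv:2610.16203.
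\bibitem{EKL} D. Ellis, N. Keller, N. Lifshitz, \textit{Stability versions of Erd\H os--Ko--Rado type theorems via isoperimetry}, J. Eur. Math. Soc. 21 (2019), 3857--3902.
\bibitem{E} P. Erd\H os, \textit{A problem on independent $r$-tuples}, Ann. Univ. Sci. Budapest. 8 (1965), 93--95.
\bibitem{EG} P. Erd\H os, T. Gallai, \textit{On maximal paths and circuits of graphs}, Acta Math. Acad. Sci. Hungar. 10 (1959), 337--356.
\bibitem{EKR} P. Erd\H os, C. Ko, R. Rado, \textit{Intersection theorems for systems of finite sets}, Quart. J. Math. Oxford 12 (1961), 313--320.
\bibitem{F13} P. Frankl, \textit{Improved bounds for Erd\H os' Matching Conjecture}, J. Combin. Theory Ser. A 120 (2013), 1068--1072.
\bibitem{F17} P. Frankl, \textit{On the maximum number of edges in a hypergraph with given matching number}, Discrete Appl. Math. 216 (2017), 562--581.
\bibitem{FK19} P. Frankl, A. Kupavskii, \textit{Two problems on matchings in set families -- in the footsteps of Erd\H os and Kleitman}, J. Combin. Theory Ser. B 138 (2019), 286--313.
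\bibitem{FK22} P. Frankl, A. Kupavskii, \textit{The Erd\H os Matching Conjecture and concentration inequalities}, J. Combin. Theory Ser. B 157 (2022), 366--400.
\bibitem{HM} A. J. W. Hilton, E. C. Milner, \textit{Some intersection theorems for systems of finite sets}, Quart. J. Math. Oxford 18 (1967), 369--384.
\bibitem{HLS} H. Huang, P.-S. Loh, B. Sudakov, \textit{The size of a hypergraph and its matching number}, Combin. Probab. Comput. 21 (2012), 442--450.
\bibitem{KKL} J. Kahn, G. Kalai, N. Linial, \textit{The influence of variables on Boolean functions}, Proc. 29th IEEE Symposium on Foundations of Computer Science (1988), 68--80.
\bibitem{KLLM} P. Keevash, N. Lifshitz, E. Long, D. Minzer, \textit{Global hypercontractivity and its applications}, preprint (2021).
\bibitem{Kl} D. J. Kleitman, \textit{Maximal number of subsets of a finite set no $k$ of which are pairwise disjoint}, J. Combin. Theory 5 (1968), 157--163.
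\bibitem{K} A. Kupavskii, \textit{Rainbow version of the Erd\H os Matching Conjecture via concentration}, Combinatorial Theory 3 (2023).
\bibitem{LLPSU} A. J. Lazarus, D. E. Loeb, J. G. Propp, W. R. Stromquist, D. H. Ullman, \textit{Combinatorial games under auction play}, Games Econom. Behav. 27 (1999), 229--264.
\bibitem{L} L. Lov\'asz, \textit{Combinatorial Problems and Exercises}, North-Holland, 1979, Problem 13.31.
\bibitem{LM} T. \L uczak, K. Mieczkowska, \textit{On Erd\H os' extremal problem on matchings in hypergraphs}, J. Combin. Theory Ser. A 124 (2014), 178--194.
\bibitem{M} T. K. Mishra, \textit{Erd\H os Matching (Conjecture) Theorem}, arXiv:2602.01471.
\bibitem{T} M. Talagrand, \textit{On Russo's approximate zero-one law}, Ann. Probab. 22 (1994), 1576--1587.
\end{thebibliography}

\end{document}
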